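\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}\newcommand{\I}{\mathbb{I}}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\ct}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\New}{New}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Pl}{Pl}
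\DeclareMathOperator{\diag}{diag}

\title{Almost all diagonal cycles attached to an ordinary form\\ have non-zero $p$-adic Abel--Jacobi image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent\textbf{Abstract.} Let $f$ be a $p$-ordinary newform of weight $k\geq4$. Let $g,h$ run over the newforms of weights $l,m$ and of a fixed squarefree level, prime to that of $f$. For balanced weights, we prove that the generalised Gross--Kudla--Schoen cycle of $(f,g,h)$ has non-zero $p$-adic Abel--Jacobi image for all but $O(l+m)$ of the $\asymp lm$ pairs $(g,h)$, uniformly in $k$. For $k\geq l+m$, we prove the same for the central value $L(\frac12,f\times g\times h)$, and we also obtain non-vanishing with density one when the levels of $g$ and $h$ grow through powers of $p$.}

\tableofcontents

\section{Introduction}

Finite polynomial cohomology produces formulae for $p$-adic Abel--Jacobi images of algebraic cycles. This paper concerns the question that such formulae are meant to answer: are the cycles non-trivial? We first recall the formula for diagonal cycles, then state our results, and finally comment on their scope.

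\subsection{Diagonal cycles and the $p$-adic Abel--Jacobi map}

Let $k,l,m\geq4$ be even integers that are \emph{balanced}, \emph{i.e.}, each is smaller than the sum of the other two. Put $c=(k+l+m-2)/2$. Let $N'\geq5$ be prime to $p$, and let $W$ be the product of the smooth projective Kuga--Sato varieties of level $\Gamma_1(N')$ and weights $k,l,m$. Darmon and Rotger \cite{DR} constructed a null-homologous cycle $\Delta_{k,l,m}\in\mathrm{CH}^c(W)_{\Q}$, defined over $\Q$. Its $p$-adic Abel--Jacobi image is a functional
\[
\AJ_p(\Delta_{k,l,m})\in\left(\Fil^cH^{2c-1}_{\mathrm{dR}}(W_{\Q_p})\right)^\vee .
\]
It can be computed by Besser's theory \cite{Bes}. Write $\theta=q\,d/dq$, write $e$ for Hida's ordinary projector, and use a superscript $[p]$ for $p$-depletion.

\begin{Theorem}[{\cite[Theorem 3.14]{DR}, \cite[Theorem A]{BSV}; see also \cite[Theorem 3.9]{Hua}}]\label{DR}
Let $f$ be a $p$-ordinary newform of weight $k$ and level dividing $N'$. Let $\breve g,\breve h$ be cusp forms on $\Gamma_0(N')$ of weights $l,m$ that are eigenvectors of $T_\ell$ for all $\ell\nmid N'$. For every class $\eta$ in the unit-root subspace of the $f$-isotypic de Rham cohomology of level $N'$,
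\[
\AJ_p(\Delta_{k,l,m})(\eta\otimes\omega_{\breve g}\otimes\omega_{\breve h})=\mathcal E\cdot\left\langle\eta,\ e\big(\theta^{(k-l-m)/2}\breve g^{[p]}\cdot\breve h\big)\right\rangle ,
\]
where $\mathcal E$ is an explicit factor, non-zero by the Weil bounds. The functionals $\langle\eta,\cdot\rangle$ span the dual of the $f$-isotypic part of the space of ordinary forms of tame level $N'$.
\end{Theorem}

Huang and Wu \cite{HW} developed finite polynomial cohomology with coefficients, and used it to obtain the analogous formula on compact Shimura curves.

Suppose all the finite local root numbers of a triple of newforms $(f,g,h)$ are $+1$. Then the global root number is $-1$ for balanced weights, and $+1$ when $k\geq l+m$. The conjectures of Beilinson, Bloch and Kato, combined with the expectation that orders of vanishing are usually minimal, suggest the following:
\begin{enumerate}
\item[$\bullet$] in the first case, the $(f,g,h)$-component of $\AJ_p(\Delta_{k,l,m})$ is almost always non-zero;
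\item[$\bullet$] in the second case, $L(\frac12,f\times g\times h)$ is almost always non-zero.
\end{enumerate}
Earlier work in this direction includes the non-triviality of the whole Gross--Kudla--Schoen cycle of certain modular curves \cite{KLQY}, and the non-vanishing results that follow from first moments \cite{FW}. These results do not reach almost all isotypic components.

\subsection{An overview of the results}

Fix coprime positive integers $N$ and $M$, with $M$ squarefree, and a prime $p\geq5$ not dividing $NM$. Let $\New_l(L)$ be the set of newforms of weight $l$, level $L$ and trivial character. In the triples below, at each prime one of the three local representations is an unramified principal series. Hence all finite local root numbers are $+1$.

\begin{Theorem}\label{A}
There are a constant $C$ and a level $N'$, both depending only on $(N,M,p)$, with the following property. Let $k,l,m\geq4$ be even and let $f\in\New_k(N)$ be ordinary at $p$. Then, for all but at most $C(l+m)$ pairs $(g,h)\in\New_l(M)\times\New_m(M)$:
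\begin{enumerate}
\item[(i)] if $(k,l,m)$ is balanced, the $(f,g,h)$-isotypic component of $\AJ_p(\Delta_{k,l,m})$ at level $N'$ is non-zero;
\item[(ii)] if $k\geq l+m$, then $L(\frac12,f\times g\times h)\neq0$.
\end{enumerate}
\end{Theorem}

For large $l,m$ there are $\asymp lm$ pairs in all, so the exceptions have density $O(1/\min(l,m))$. Nothing is assumed about the slopes of $g$ and $h$, or about any residual representation. The bound has the size of the diagonal $g=h$, on which vanishing can be forced: if $N=M=1$ and $k\equiv2\bmod4$, then $L(\frac12,f\times g\times g)=0$ for every $g$.

\begin{Corollary}\label{B}
In case (i), for every non-exceptional pair, the cycle gives a non-zero class in the Bloch--Kato Selmer group $H^1_f(\Q,V_{fgh})$ of the self-dual twist of $V_f\otimes V_g\otimes V_h$. If moreover $l+m\geq k+4$, the Hecke translates of $\Delta_{k,l,m}$ generate a subgroup of the Griffiths group of $W_{\overline\Q}$ of rank at least
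\[
\#\New_l(M)\cdot\#\New_m(M)-C(l+m).
\]
\end{Corollary}

The central values can also be treated in the depth aspect.

\begin{Theorem}\label{C}
Let $l,m\geq2$ be even, let $k\geq l+m$, and let $f\in\New_k(N)$ be ordinary at $p$. As $a\to\infty$, we have $L(\frac12,f\times g\times h)\neq0$ for all but $O(p^{3a/2})$ of the $\asymp p^{2a}$ pairs $(g,h)\in\New_l(Mp^a)\times\New_m(Mp^a)$.
\end{Theorem}

The proofs have three steps.
\begin{enumerate}
\item[$\bullet$] The Abel--Jacobi images and the central values are governed by a single ideal $I_f$ in the tensor square of the big Hecke algebra.
\item[$\bullet$] If $I_f$ vanished too often, completed homology would produce two sets $\cA,\cB$ of forms of weight $2$, each of positive density, such that \emph{all} triple product periods on $\{f\}\times\cA\times\cB$ vanish.
\item[$\bullet$] No such sets exist (Theorem \ref{blocks}). This is an archimedean statement, proved by homogeneous dynamics, and it is the main new ingredient.
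\end{enumerate}

\subsection{Some further remarks}

\paragraph{Origin of the methods.} The ideal $I_f$ is a version of the $p$-adic $L$-function over universal deformation spaces introduced by Loeffler \cite{Loe}, following Hida. Counting classical forms by ranks of Iwasawa modules goes back to Harris \cite{Har} and Calegari--Emerton \cite{CE}. In the weight aspect we rely on Fu's theorem \cite{Fu}. Ratner's theorems were brought to non-vanishing problems by Vatsal \cite{Vat} and Cornut--Vatsal \cite{CV}, and to averages of Gan--Gross--Prasad periods by Nelson--Venkatesh \cite{NV}. Proposition \ref{QE} is in the spirit of quantum ergodicity on expanders \cite{AL}.

\paragraph{What is not proved.} We need $f$ to be ordinary and of weight at least $4$. We obtain nothing when the weight of $g$ or $h$ is dominant. We give no upper bound for Selmer groups, and our constants are ineffective.

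\subsection*{Structure of the paper}
In \S\ref{s2} we collect facts on Iwasawa modules and completed homology. The ideal $I_f$ is constructed and interpreted in \S\ref{s3}. Theorem \ref{blocks} is proved in \S\ref{s4}. The results above are deduced in \S\ref{s5}.

\subsection*{Conventions and notations}
\begin{enumerate}
\item[$\bullet$] We fix an isomorphism $\C\cong\Qb$. All newforms have trivial character. For $g=\sum a_j(g)q^j$ we put $g^\flat=\sum_{(j,Mp)=1}a_j(g)q^j$.
\item[$\bullet$] We put $G=\mathrm{PGL}_2$. The automorphic representation of $G(\A)$ attached to $g$ is $\pi_g$, and its finite part is $\pi_g^\infty$. All its local components are tempered.
\item[$\bullet$] For $n\geq1$, let $K_n=\ker(G(\Z_p)\to G(\Z/p^n))$ and $d_n=[K_1:K_n]=p^{3n-3}$. The group $K_1$ is isomorphic to the first congruence subgroup of $\mathrm{SL}_2(\Z_p)$.
\item[$\bullet$] We put $V_l=\mathrm{Sym}^{l-2}\otimes\det^{1-l/2}$, a representation of $G$ over $\Qb$.
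\item[$\bullet$] The \emph{type} of $g\in\New_l(Mp^a)$ is the tuple of signs $\varepsilon=(a_\ell(g)\ell^{1-l/2})_{\ell\mid M}$. It determines $\pi_{g,\ell}$ for $\ell\mid M$.
\end{enumerate}

\section{Preliminaries: Iwasawa modules and completed homology}\label{s2}

This section contains the counting tools that we need. The material is essentially known.

\subsection{Iwasawa modules}

Let $\mathcal K$ be $K_1$ or $K_1^2$, and put $\Lambda=\Z_p[[\mathcal K]]\otimes_{\Z_p}\Qb$. This ring is an increasing union of noetherian domains, so it has a division ring of fractions. A finitely generated $\Lambda$-module $Q$ is torsion if and only if $\Hom_\Lambda(Q,\Lambda)=0$.

\begin{Lemma}\label{harris}
Let $Q$ be a finitely generated $\Lambda$-module. Choose an integer $n_i\geq1$ for each factor of $\mathcal K$, and put $R=\Qb[\prod_iK_1/K_{n_i}]$ and $n=\min n_i$.
\begin{enumerate}
\item[(i)] If $Q$ is torsion and $V$ is a fixed algebraic representation of $\mathcal K$, then $\dim\Hom_\Lambda(Q,R\otimes V)=O(p^{-n}\dim R)$.
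\item[(ii)] If $Q$ is not torsion, the right $R$-module $\Hom_\Lambda(Q,R)$ contains a copy of a right ideal of $R$ of codimension $O(p^{-n}\dim R)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We claim that the kernel of a non-zero $\delta\in\Lambda$ on $R\otimes V$ has dimension $O(p^{-n}\dim R)$. Scale $\delta$ so that it is integral, with non-zero reduction over the residue field $\mathbb F$. It suffices to bound the cokernel of this reduction. As $\mathcal K$ is pro-$p$, the reduction of a lattice in $V$ is an iterated extension of trivial representations, so we may take $V$ trivial.

Since $\mathcal K$ is uniform, the graded ring of $\mathbb F[[\mathcal K]]$ for its maximal ideal is a polynomial ring. That of $\mathbb F[\prod K_1/K_{n_i}]$ is its quotient by the $p^{n_i-1}$-th powers of the variables. The cokernel therefore has dimension at most the number of monomials in this quotient that are not divisible by the leading monomial of $\operatorname{gr}\delta$. The claim follows.

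A torsion module is a quotient of a finite sum of modules $\Lambda/\Lambda\delta$, which gives (i). For (ii), choose $\psi:Q\to\Lambda$ with a non-zero value $\delta$. The map $R\to\Hom_\Lambda(Q,R)$, $x\mapsto\psi(\cdot)x$, is right $R$-linear, and its kernel lies in that of $\delta$. We conclude because $R$ is semisimple.
\end{proof}

\begin{Theorem}[Fu]\label{fu}
Let $0\neq\delta\in\Z_p[[K_1^2]]$. There are constants $C$ and $b$ such that, for all $\delta'\equiv\delta\bmod p^b$ and all $l,m$, the kernel of $\delta'$ on $V_l\boxtimes V_m$ has dimension at most $C(l+m)$.
\end{Theorem}

For $\delta'=\delta$ this is \cite[Theorem 1.4]{Fu}. The uniformity in $\delta'$ is part of its proof. Indeed, $\delta$ is generic by \cite[Theorem 1.5]{Fu}, and the bound in the proof of \cite[Theorem 3.2]{Fu} depends only on $\delta$ modulo $p^{n_\delta}$, where $n_\delta$ is given by \cite[Lemma 3.1]{Fu}.

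\subsection{Completed homology}

Let $Y_n$ be the open modular curve for $G$ of level $K_0(M)$ away from $p$ and $K_n$ at $p$. Let $\T_n$ be the $\Z_p$-algebra generated by the $T_\ell$, $\ell\nmid Mp$, acting on $H^1(Y_n,\Z_p)$. Put $\T=\varprojlim\T_n$. For a type $\varepsilon$, put
\[
\M_\varepsilon=\Big(\varprojlim_nH_1(Y_n,\Z_p)\Big)\Big/(U_\ell-\varepsilon_\ell:\ell\mid M).
\]
This is a finitely generated $\Z_p[[K_1]]$-module with a commuting continuous action of $\T$.

The completed $H^0$ of the tower is finite-dimensional, with trivial action of $K_1$. Moreover $H^i(K_n,V_l)=0$ for $i=1,2$, by Lazard's theorem and Whitehead's lemmas. Emerton's spectral sequence \cite{Eme} therefore gives
\begin{equation}\label{control}
\Hom_{\Z_p[[K_1]]}\big(\M_\varepsilon,\Qb[K_1/K_n]\otimes V_l\big)=H^1(Y_n,V_l)^{U_\ell=\varepsilon_\ell}=:H_\varepsilon(n,l).
\end{equation}
By the Eichler--Shimura isomorphism, this is a semisimple $\T$-module, and
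\begin{equation}\label{ES}
H_\varepsilon(n,l)=\mathrm{Eis}\oplus\bigoplus_g\big(\pi_{g,p}^{K_n}\big)^{\oplus2},\qquad\dim\mathrm{Eis}=O(p^{2n}).
\end{equation}
Here $g$ runs over the newforms of weight $l$, type $\varepsilon$ and level $Mp^a$, $a\geq0$. On the summand of $g$, the algebra $\T$ acts by the continuous character $\lambda_g$ with $\lambda_g(T_j)=a_j(g)j^{1-l/2}$.

\section{The triple product $p$-adic $L$-function}\label{s3}

Throughout this section, $f\in\New_k(N)$ is ordinary at $p$ and $k\geq4$.

\subsection{The construction}

For a continuous $\Z_p$-linear map $\lambda:\T\to\Z_p$, put $G_\lambda=\sum_{(j,Mp)=1}\lambda(T_j)q^j$. This is a $p$-adic modular form of weight $2$ and tame level $M^2$. Indeed, $\lambda$ is a uniform limit of functionals that factor through some $\T_n$. For such a functional, $G_\lambda$ is a linear combination of depleted classical eigenforms of weight $2$, and it has integral $q$-expansion.

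For $d\geq1$ prime to $Mp$, define
\[
\Xi_{f,d}(\lambda,\lambda')=\pr_f\,e\left(\theta^{k/2-2}G_\lambda(q)\cdot G_{\lambda'}(q^d)\right).
\]
By Hida's theory \cite{Hid}, the ordinary projection lies in the finite-dimensional space of classical ordinary forms of weight $k$ and tame level $NM^2d$. We have written $\pr_f$ for the $f$-isotypic projector on that space.

The coordinates of $\Xi_{f,d}$ are bounded bilinear forms in $(\lambda,\lambda')$. By duality they are elements of $(\T\ct\T)\otimes\Qb$. Let $I_{f,D}$ be the ideal generated by these coordinates for $d$ in a set $D$. Let $I_f$ be the ideal obtained from all $d$.

Let $g\in\New_l(Mp^a)$ and $h\in\New_m(Mp^{a'})$. We have $G_{\lambda_g}=\theta^{1-l/2}g^\flat$ and $e\theta=0$. The Leibniz rule thus gives, up to a non-zero scalar,
\begin{equation}\label{spec}
\Xi_{f,d}(\lambda_g,\lambda_h)=\pr_f\,e\left(\theta^{(k-l-m)/2}g^\flat(q)\cdot h^\flat(q^d)\right).
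\end{equation}

\subsection{The values at classical points}

\begin{Proposition}\label{bal}
Suppose $g,h$ have level $M$ and $(k,l,m)$ is balanced, with $l,m\geq4$. Let $N'\geq5$ be prime to $p$ and divisible by $NM^2d$. If $\Xi_{f,d}(\lambda_g,\lambda_h)\neq0$, then the $(f,g,h)$-component of $\AJ_p(\Delta_{k,l,m})$ at level $N'$ is non-zero.
\end{Proposition}

\begin{proof}
Apply Theorem \ref{DR} to the $M$-depletions $\breve g,\breve h$ of $g(q),h(q^d)$, and use \eqref{spec}. Depleting $\breve h$ at $p$ changes nothing, because $U_p$ kills the product of a $p$-depleted series and a series in $q^p$.
\end{proof}

Now suppose $k=l+m+2j$ with $j\geq0$. The $j$-th Rankin--Cohen bracket, followed by the $f$-isotypic projection, is a $G(\A_f)$-equivariant map
\[
\Phi_{f,g,h}:\pi_g^\infty\otimes\pi_h^\infty\to\pi_f^\infty .
\]
We must check that depleted vectors detect this map.

\begin{Lemma}\label{local}
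Let $\pi_1,\pi_2,\pi_3$ be irreducible tempered representations of $G(\Q_\ell)$, with $\pi_1$ unramified, and let $\Phi:\pi_2\otimes\pi_3\to\pi_1$ be a non-zero equivariant map. Let $\xi$ be the projection of $\pi_1$ onto a one-dimensional quotient of its Jacquet module. Let $W_2,W_3$ be the characteristic functions of $\Z_\ell^\times$ in the Kirillov models of $\pi_2,\pi_3$. Then $\xi\Phi(W_2\otimes W_3)\neq0$.
\end{Lemma}

\begin{proof}
The form $\beta=\xi\Phi$ is non-zero and invariant under the upper unipotent subgroup. It transforms under $\diag(y,1)$ by $\chi(y)|y|^{1/2}$, with $\chi$ unitary and unramified. So, on $\mathcal S\otimes\mathcal S$ with $\mathcal S=C_c^\infty(\Q_\ell^\times)$, it has the form
\[
\beta(W\otimes W')=c_0\int W(y)W'(-y)\chi(y)^{-1}|y|^{-1/2}\,d^\times y .
\]
We need $c_0\neq0$. The unipotent coinvariants of $\mathcal S$ vanish, and $\pi_i/\mathcal S$ is the Jacquet module of $\pi_i$. If $c_0=0$, then $\beta$ therefore factors through the tensor product of the two Jacquet modules. By temperedness, the characters occurring there have absolute value $|y|^\sigma$ with $\sigma\geq1$. This is a contradiction.
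\end{proof}

\begin{Proposition}\label{unbal}
Suppose $k\geq l+m$. The ideal $I_f$ vanishes at $(\lambda_g,\lambda_h)$ if and only if $\Phi_{f,g,h}=0$. If it does not vanish there, then $L(\frac12,f\times g\times h)\neq0$.
\end{Proposition}

\begin{proof}
Since $e\theta=0$, the bracket of forms $F,F'$ of weights $l,m$ satisfies
\[
e[F,F']_j=\pm\tbinom{k-2}{j}\,e(\theta^jF\cdot F').
\]
So \eqref{spec} is a non-zero multiple of $e\,\Phi_{f,g,h}(g^\flat\otimes h^\flat(q^d))$. This gives one implication.

Conversely, suppose $\Phi_{f,g,h}\neq0$. The forms $g^\flat,h^\flat$ have the local components $W_2,W_3$ of Lemma \ref{local} at each prime dividing $Mp$. Apply that lemma successively at the primes dividing $M$, and then at $p$. At $p$, choose the quotient $\xi$ on which $U_p$ acts by the unit root, so that $\xi e=\xi$. We find that $e\,\Phi_{f,g,h}$ is non-zero on some vector with these components at $Mp$. Away from $Mp$, the Cartan decomposition shows that the vectors $g(q)\otimes h(q^d)$ generate the tensor product under the diagonal action. Hence \eqref{spec} is non-zero for some $d$.

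Finally, a non-zero $\Phi_{f,g,h}$ gives a non-zero trilinear period on $\pi_f\otimes\pi_g\otimes\pi_h$. This forces the central value to be non-zero, by \cite{HK}.
\end{proof}

\section{Triple product periods on sets of positive density}\label{s4}

This section is archimedean, and ordinarity plays no role in it.

\subsection{The statement and the test vectors}

\begin{Theorem}\label{blocks}
Let $f\in\New_k(N)$ with $k\geq4$. Let $\cA$ and $\cB$ be sets of newforms of weight $2$ and levels $Mp^a$, $a\geq0$, of types $\varepsilon$ and $\varepsilon'$ respectively. Put $\cA_n=\bigoplus_{g\in\cA}\pi_{g,p}^{K_n}$, and define $\cB_n$ likewise. Suppose that, along an infinite sequence of $n$,
\begin{enumerate}
\item[(a)] $\cA_n^{\oplus2}$ contains a subrepresentation of $\C[K_1/K_n]$ of codimension $o(d_n)$;
\item[(b)] $\dim\cB_n\gg d_n$.
\end{enumerate}
Then $\Phi_{f,g,h}\neq0$ for some $g\in\cA$ and $h\in\cB$.
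\end{Theorem}

For the rest of the section we suppose that all these maps vanish, and $n$ runs through the given sequence.

Put $X=G(\Q)\backslash G(\A)$ and $G'=G(\R)\times G(\A_f^p)$. Normalise Haar measures so that $X$, $K_1$ and the groups $G(\Z_\ell)$, $\ell\neq p$, have volume $1$. Let $S$ consist of $\infty$ and the primes dividing $NM$. Let $\cT=\prod_{\ell\nmid Mp}[-2,2]$ be the compact space of tempered Satake parameters.

For vectors in three tempered representations of $G(\Q_v)$, put
\[
\mathcal I_v(\varphi,u,w)=\int_{G(\Q_v)}\langle s\varphi,\varphi\rangle\langle su,u\rangle\langle sw,w\rangle\,ds .
\]
We use the following facts from \cite{Ich} and \cite[Lemma 3.4.2]{MV}. The integral converges absolutely and comes from an invariant positive semi-definite form on the tensor product. This form is non-zero if one of the representations is a principal series. On three spherical unit vectors, $\mathcal I_v$ is a continuous and strictly positive function of the Satake parameters.

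We choose unit vectors $\varphi_v\in\pi_{f,v}$, $u_v\in\pi_{g,v}$ and $w_v\in\pi_{h,v}$ for $v\neq p$.
\begin{enumerate}
\item[$\bullet$] At $\infty$, take vectors of weights $-k$, $k-2$ and $2$. The vector $u_\infty\otimes w_\infty$ has a non-zero component on the lowest weight vector of the holomorphic discrete series of weight $k$. So $\mathcal I_\infty>0$ by Schur orthogonality.
\item[$\bullet$] At $\ell\mid M$, the three representations are fixed. Take any vectors with $\mathcal I_\ell>0$.
\item[$\bullet$] At $\ell\mid N$, take $u_\ell$ spherical, and take $w_\ell$ to be the translate of a spherical vector by some $t\in G(\Q_\ell)$. Such tensors $u_\ell\otimes w_\ell$ generate $\pi_{g,\ell}\otimes\pi_{h,\ell}$. By compactness, there are finitely many choices of $(\varphi_\ell,t)$ for which the sum of the $\mathcal I_\ell$ is strictly positive on $[-2,2]^2$.
\item[$\bullet$] Elsewhere, take spherical vectors.
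\end{enumerate}
We thus have finitely many \emph{choices} in all. Constants and subsequences below are taken to work for all of them.

Fix a choice. Let $\varphi\in\pi_f$ be the resulting vector, taken spherical at $p$. For $\tau\in\cT$, let $u(\tau)$ and $w(\tau)$ be the resulting vectors in the representations of $G'$ with Satake parameters $\tau$. We realise $\cA_n$ in $L^2(X)$ as $\bigoplus_{g}u(\tau_g)\otimes\pi_{g,p}^{K_n}$. We replace $\cB_n$ by the complex conjugate of $\bigoplus_hw(\tau_h)\otimes\pi_{h,p}^{K_n}$. Let $A_n(x,y)$ and $B_n(x,y)$ be the kernels of the orthogonal projections onto these spaces, and put
\[
\mu_n=d_n^{-1}A_n(x,y)\overline{B_n(x,y)}\,dx\,dy .
\]

Take two holomorphic forms of weight $2$, raise the first to weight $k-2$, and multiply. The holomorphic projection of the product is a multiple of their bracket. Our assumption therefore gives $\int_X\varphi(xt)a(x)\overline{b(x)}\,dx=0$ for $a\in\cA_n$, $b\in\cB_n$ and $t\in G(\Q_p)$. Summing the squared absolute values over orthonormal bases, we obtain
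\begin{equation}\label{vanish}
\int_{X\times X}\varphi(xt)\overline{\varphi(yt)}\,d\mu_n=0\qquad(t\in G(\Q_p)).
\end{equation}
We shall average \eqref{vanish} over $t$. In the limit only the set
\[
\cL=\{(x,xs):x\in X,\ s\in G'\}
\]
will contribute, and its contribution cannot vanish for every choice.

\subsection{The kernels near $\cL$}

Everything in this subsection applies equally to $\cB_n$.

\begin{Lemma}\label{sup}
There are a constant $C$ and a compact set $\Omega_0=\Omega_S\times\prod_{\ell\notin S\cup\{p\}}G(\Z_\ell)$ in $G'$ such that, for all $n$, all $a\in\cA_n$ and all $x\in X$,
\[
|a(x)|^2\leq C\int_{\Omega_0}|a(xs)|^2ds\qquad\text{and}\qquad A_n(x,x)\leq Cd_n .
\]
\end{Lemma}

\begin{proof}
At $\infty$ and at $\ell\mid M$, the vector $u_v$ is a $K$-finite vector of a fixed irreducible representation. Hence one function in $C_c(G')$, supported on a set $\Omega_0$ of the stated shape, acts as the identity on every $\cA_n$. The first bound follows by Cauchy--Schwarz.

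For the same reason, $\cA_n$ is obtained from a space of holomorphic cusp forms of weight $2$ on $Y_n$ by a fixed convolution, which is a multiple of an isometry. It therefore suffices to show $y^2|F|^2\ll d_n\|F\|^2$ for such a form $F$. In a cusp of width $b$, write $y|F|=ye^{-2\pi y/b}|F/q|$. By the maximum principle, its maximum on $y\geq b$ is attained on $y=b$. Outside these cusp regions, the injectivity radius of $Y_n$ is bounded below, since $Y_n$ is an unramified cover of $Y_1$. As $Y_n$ has area $\asymp d_n$, the mean value inequality gives the bound.
\end{proof}

Given compact sets in $X$ and $G'$, the map $(s,z)\mapsto xsz$ is injective for $x,s$ in these sets and $z\in K_r$, once $r$ is large. This holds because $G(\Q)$ is discrete in $G(\A)$ and injects into $G(\Q_p)$. We can therefore choose compact sets $\Omega_r$ exhausting $G'$, bi-invariant under $G(\widehat\Z^p)$, such that the sets
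\[
X_r=\{x\in X:(s,z)\mapsto xsz\text{ is injective on }\Omega_r\times K_r\}
\]
eventually contain any given compact subset of $X$. Each $X_r$ is stable under $G(\widehat\Z^p)K_1$. For $n\geq r$, $x\in X$ and $s\in G'$, put
\[
\kappa_A(x,s)=\mathbf 1_{X_r}(x)\,\big(d_n^{-1}A_n(x,xsz)\big)_{z\in K_r/K_n}\in\ell^2(K_r/K_n),\qquad\kappa_A(s)=\int_X\kappa_A(x,s)\,dx .
\]
From now on, $o(1)$ denotes a quantity whose absolute value has $\limsup_r\limsup_n$ equal to $0$.

\begin{Lemma}\label{bessel}
There is a constant $C$ with the following property. Let $s_1,\dots,s_j\in G'$ be such that the sets $s_i\Omega_0$ are pairwise disjoint. Then, for large $r$, all $n\geq r$ and all $x$, we have $\sum_i\|\kappa_A(x,s_i)\|^2\leq C$, and convolution by $\kappa_A(x,s_1)$ on $\ell^2(K_r/K_n)$ has norm at most $C$.
\end{Lemma}

\begin{proof}
Let $x\in X_r$. For large $r$, the first bound of Lemma \ref{sup} and injectivity give
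\[
\sum_i\sum_{z\in K_r/K_n}|a(xs_iz)|^2\ll d_n\|a\|^2\qquad(a\in\cA_n).
\]
Take $a=A_n(\cdot,x)$, for which $\|a\|^2=A_n(x,x)\ll d_n$. This gives the first assertion. Since $\cA_n$ is stable under $K_1$, the convolution has matrix $d_n^{-1}A_n(xz,xs_1z')$. This is $d_n^{-1}$ times the composite of an evaluation map and the adjoint of another. Both have norm $\ll d_n^{1/2}$ by the same inequality.
\end{proof}

\begin{Proposition}\label{QE}
For each $s\in G'$, we have $\int_X\|\kappa_A(x,s)-\kappa_A(s)\|^2dx=o(1)$.
\end{Proposition}

\begin{proof}
The function $\psi=\kappa_A(\cdot,s)$ is invariant under a compact open $K'\subset G(\A_f^p)$ independent of $r$ and $n$. Only finitely many quadratic id\`ele class characters $\chi$ have $\chi\circ\det$ trivial on $K'$. Let $P$ be a finite set of large primes such that each non-trivial such $\chi$ equals $-1$ on half of $P$. We may assume that $s_\ell=1$ and $G(\Z_\ell)\subset K'$ for $\ell\in P$.

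\medskip\noindent\textbf{Step 1.} On the orthogonal complement of the functions $\chi\circ\det$ in $L^2(X/K')$, we have $\|T_\ell\|\leq2\ell^{3/4}\leq(\ell+1)/2$ by \cite{GJ}. Put $t^{(\ell)}=\diag(\ell,1)\in G(\Q_\ell)$. Then
\begin{equation}\label{gap}
\sum_{\ell\in P}\|\psi(\cdot\,t^{(\ell)})-\psi\|^2=2\sum_{\ell\in P}\Big\langle\Big(1-\frac{T_\ell}{\ell+1}\Big)\psi,\psi\Big\rangle\geq\#P\cdot\|\psi-\kappa_A(s)\|^2 .
\end{equation}

\noindent\textbf{Step 2.} Regard $G(\Q_\ell)/G(\Z_\ell)$ as a tree, and let $t$ lie at distance two from the origin. By $G(\Z_\ell)$-invariance, $\eta_\ell=\int_X\|\kappa_A(x,st)\|^2dx$ does not depend on $t$. There are $\ell(\ell+1)$ vertices at distance two, so Lemma \ref{bessel} gives, for large $r$,
\begin{equation}\label{tail}
\sum_{\ell\in P}\ell(\ell+1)\eta_\ell\leq C .
\end{equation}

\noindent\textbf{Step 3.} Let $t_0=t^{(\ell)},t_1,\dots,t_\ell$ represent the neighbours of the origin. The projection onto $\cA_n$ commutes with $T_\ell$, so
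\[
\sum_iA_n(xt_i,y)=\sum_iA_n(x,yt_i).
\]
Take $y=xt_0sz$, and suppose that $x$ and all the $xt_i$ lie in $X_r$. After division by $d_n$, the left side is $\psi(xt_0)$ plus the $\ell$ terms $\kappa_A(xt_i,st_i^{-1}t_0)$ with $i\neq0$. The right side is $\psi(x)$ plus $\ell$ terms $\kappa_A(x,st_0t_i)$ with $t_0t_i$ at distance two. Each of these $2\ell$ terms has $L^2$-norm $\eta_\ell^{1/2}$. The excluded set of $x$ has measure $o(1)$, and all terms are bounded. Hence
\[
\|\psi(\cdot\,t^{(\ell)})-\psi\|\leq2\ell\eta_\ell^{1/2}+o(1).
\]
By \eqref{gap} and \eqref{tail}, we get $\|\psi-\kappa_A(s)\|^2\leq4C/\#P+o(1)$. The set $P$ can be arbitrarily large, so we are done.
\end{proof}

\subsection{The limit measure on $\cL$}

\begin{Proposition}\label{nu}
After passing to subsequences of $n$ and $r$, there is a non-zero finite positive measure $\nu$ on $\cT\times\cT$, independent of the choice, such that $\langle\kappa_A(s),\kappa_B(s)\rangle=\overline{c(s)}+o(1)$ for every $s\in G'$, where
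\[
c(s)=\int\langle su(\tau),u(\tau)\rangle\,\langle sw(\tau'),w(\tau')\rangle\,d\nu(\tau,\tau').
\]
\end{Proposition}

\begin{proof}
Let $\sigma$ run over the irreducible representations of $K_r/K_n$, with Plancherel measure $\Pl(\sigma)=(\dim\sigma)^2/[K_r:K_n]$. The function $\kappa_A(s)$ is a class function. Put
\[
\widehat\kappa_A(s,\sigma)=(\dim\sigma)^{-1}\sum_z\kappa_A(s)(z)\operatorname{tr}\sigma(z).
\]
Then $|\widehat\kappa_A(s,\sigma)|\leq C$ by Lemma \ref{bessel}, and
\begin{equation}\label{parseval}
\langle\kappa_A(s),\kappa_B(s)\rangle=\sum_\sigma\Pl(\sigma)\,\widehat\kappa_A(s,\sigma)\overline{\widehat\kappa_B(s,\sigma)} .
\end{equation}
If $a$ runs over an orthonormal basis of the isotypic part $\cA_n^\sigma$, then
\[
\Pl(\sigma)\,\widehat\kappa_A(s,\sigma)=d_n^{-1}\sum_a\langle\mathbf 1_{X_r}a,sa\rangle .
\]
Deleting $\mathbf 1_{X_r}$ replaces $\widehat\kappa_A(s,\sigma)$ by $\int\overline{\langle su(\tau),u(\tau)\rangle}\,d\alpha_\sigma(\tau)$, where
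\[
\alpha_\sigma=\frac1{d_n\Pl(\sigma)}\sum_{g\in\cA}\dim\big(\pi_{g,p}^{K_n}\big)^\sigma\cdot\delta_{\tau_g}.
\]
By Cauchy--Schwarz and Lemma \ref{sup}, this change has norm $O(\operatorname{vol}(X\smallsetminus X_r)^{1/2})=o(1)$ in $L^1(\Pl)$. Define $\beta_\sigma$ from $\cB_n$ in the same way.

Call $\sigma$ \emph{good} if $\alpha_\sigma$ and $\beta_\sigma$ have mass at most $C+1$. Taking $s=1$ above, we see that the other $\sigma$ have total Plancherel measure $o(1)$, and that they contribute $o(1)$ to $\sum_\sigma\Pl(\sigma)\beta_\sigma(\cT)=\dim\cB_n/d_n$. Put
\[
\nu_{r,n}=\sum_{\sigma\text{ good}}\Pl(\sigma)\,\alpha_\sigma\times\beta_\sigma .
\]
These measures have bounded mass and do not depend on the choice. Let $\nu=\lim_r\lim_n\nu_{r,n}$ along subsequences. The formula for $\langle\kappa_A(s),\kappa_B(s)\rangle$ follows from \eqref{parseval}.

It remains to see that $\nu\neq0$. The $\sigma$-isotypic part of $\C[K_1/K_n]$ has dimension $d_n\Pl(\sigma)$. By hypothesis (a), we therefore have $\alpha_\sigma(\cT)\geq\frac14$ outside a set of Plancherel measure $o(1)$. Hence $\nu_{r,n}$ has mass at least $\dim\cB_n/(4d_n)-o(1)$. This is bounded below by hypothesis (b).
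\end{proof}

The total variation of $\mu_n$ is at most $d_n^{-1}(\dim\cA_n\dim\cB_n)^{1/2}$, which is bounded. Passing to a further subsequence, we may assume that $\mu_n$ converges against $C_0(X\times X)$ to a finite complex measure $\mu$. The map $(x,s)\mapsto(x,xs)$ is a continuous bijection $X\times G'\to\cL$, which we use as coordinates on $\cL$.

\begin{Corollary}\label{leaf}
The restriction of $\mu$ to $\cL$ is $\overline{c(s)}\,dx\,ds$. In particular, $c\in L^1(G')$.
\end{Corollary}

\begin{proof}
Let $\Psi\in C_c(X\times G')$. Put $\Psi_r(x,y)=\sum\Psi(x,s)$, summed over the $(s,z)\in G'\times K_r$ with $xsz=y$. Then $\Psi_r\in C_c(X\times X)$, and for large $r$ at most one term is non-zero. So $\Psi_r\to\Psi\mathbf 1_{\cL}$ pointwise and boundedly. For large $r$, unfolding gives
\[
\int\Psi_r\,d\mu_n=\iint\Psi(x,s)\,\langle\kappa_A(x,s),\kappa_B(x,s)\rangle\,dx\,ds .
\]
Let $n\to\infty$ and then $r\to\infty$. The integrand is bounded by Lemma \ref{bessel}, and we conclude by Propositions \ref{QE} and \ref{nu}.
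\end{proof}

\subsection{The contribution away from $\cL$}

Let $H$ be the image of $\mathrm{SL}_2(\Q_p)$ in $G(\Q_p)$. Fix a compactly supported probability measure on $H$ whose support generates $H$ as a semigroup. Let $\rho_j$ be the average of its first $j$ convolution powers.

We use Ratner's equidistribution theorem \cite{Rat} in the form given by Benoist and Quint \cite[\S1.2]{BQ}. Let $H$ act diagonally on the quotient of $(G(\R)\times G(\Q_p))^2$ by a lattice. Then, for \emph{every} point $\mathbf x$, the measures $\mathbf x\rho_j$ converge to the invariant probability measure on a closed orbit $\mathbf x\Sigma$, where $\Sigma$ is a closed subgroup containing $H$.

\begin{Lemma}\label{ratner}
Put $F_j(x,y)=\int\varphi(xt)\overline{\varphi(yt)}\,d\rho_j(t)$. If $(x,y)\notin\cL$, then $F_j(x,y)\to0$.
\end{Lemma}

\begin{proof}
Divide $X$ by a compact open subgroup of $G(\A_f^p)$ fixing $\varphi$, and apply the theorem to $\mathbf x=(x,y)$. The $p$-adic Lie algebra of $\Sigma$ contains the diagonal of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. So it is either the diagonal or everything.

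Suppose it is the diagonal. As $\Sigma$ normalises it, the two $p$-adic components of each element of $\Sigma$ are equal. Lift $x,y$ to $G(\A)$. The stabiliser of $\mathbf x$ in $\Sigma$ comes from pairs $\gamma,\gamma'\in G(\Q)$ with
\[
x_p^{-1}\gamma x_p=y_p^{-1}\gamma'y_p .
\]
Let $Z\subset G_{\Q_p}$ be the Zariski closure of the group of these elements. The invariant measure on $\mathbf x\Sigma$ pushes forward to an $H$-invariant probability measure on $Z(\Q_p)\backslash G(\Q_p)$. Hence $Z=G$ by Borel's density theorem. So conjugation by $y_px_p^{-1}$ carries a Zariski dense subset of $G(\Q)$ into $G(\Q)$. Since $G$ is adjoint, we get $y_px_p^{-1}\in G(\Q)$. This means that $(x,y)\in\cL$, contrary to assumption.

Thus $\Sigma$ contains an open subgroup of $G(\Q_p)^2$. Conjugating by the diagonal $H$, we see that it contains $H\times1$. So $\lim_jF_j(x,y)$, which is the integral of $\varphi\otimes\overline\varphi$ over $\mathbf x\Sigma$, is unchanged if the first $\varphi$ is replaced by the $K_1$-average of $t\varphi$, for any $t\in H$. These averages lie in a fixed finite-dimensional space of bounded functions. They tend to $0$ as $t\to\infty$, by the decay of matrix coefficients of $\pi_{f,p}$. Hence the limit is $0$.
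\end{proof}

\subsection{Proof of Theorem \ref{blocks}}

The functions $F_j$ lie in $C_0(X\times X)$ and are uniformly bounded. By \eqref{vanish}, we have $\int F_j\,d\mu=0$. By Lemma \ref{ratner} and dominated convergence, it follows that $\int_{\cL}F_j\,d\mu\to0$. On the other hand, $\int_XF_j(x,xs)\,dx=\langle\varphi,s\varphi\rangle$ for every $j$. Corollary \ref{leaf} therefore gives
\begin{equation}\label{zero}
\int_{G'}\langle s\varphi,\varphi\rangle\,c(s)\,ds=0 .
\end{equation}

For a set $P$ of primes outside $S\cup\{p\}$, let $G_P$ be the restricted product of the $G(\Q_\ell)$ for $\ell\in P$, times the product of the $G(\Z_\ell)$ over the remaining $\ell\notin S\cup\{p\}$. For finite $P$, Fubini's theorem shows that the part of \eqref{zero} over $G(\Q_S)\times G_P$ equals $\int\prod_{v\in S\cup P}\mathcal I_v\,d\nu$. This tends to $0$ as $P$ grows, because $c\in L^1(G')$.

Now sum over the finitely many choices. Each local factor becomes a continuous, strictly positive function on $\cT^2$. As $\nu$ is positive, any finitely many factors may be removed. So, for every finite set $P_0$,
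\begin{equation}\label{drop}
\lim_P\int\prod_{\ell\in P\smallsetminus P_0}\mathcal I_\ell\,d\nu=0 .
\end{equation}

Let $P_0^c$ be the set of all primes outside $S\cup\{p\}\cup P_0$. The function $c$ is integrable on $G_{\emptyset^c}$. Indeed, $c\in L^1(G')$, and for $s\in G_{\emptyset^c}$ and $s'\in G(\Q_S)$ near $1$, the value $c(s's)$ is $c(s)$ times a non-zero continuous function of $s'$. Hence \eqref{drop} says that
\[
\int_{G_{P_0^c}}\langle s\varphi,\varphi\rangle\,c(s)\,ds=0 .
\]
As $P_0$ grows, the groups $G_{P_0^c}$ decrease to the compact open subgroup $G_\emptyset$. By dominated convergence, the integral tends to $c(1)=\nu(\cT^2)$, which is positive by Proposition \ref{nu}. This contradiction proves the theorem. \qed

\section{Non-vanishing with density one}\label{s5}

We now combine \S\ref{s3} and \S\ref{s4}. Fix types $\varepsilon,\varepsilon'$, and consider the finitely generated modules
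\[
Q_f=\big((\M_\varepsilon\ct\M_{\varepsilon'})\otimes\Qb\big)/I_f,\qquad Q_{f,D}=\big((\M_\varepsilon\ct\M_{\varepsilon'})\otimes\Qb\big)/I_{f,D}
\]
over $\Z_p[[K_1^2]]\otimes\Qb$. By \eqref{control},
\begin{equation}\label{count}
\Hom\big(Q_f,\ \Qb[K_1/K_{n'}\times K_1/K_n]\otimes(V_l\boxtimes V_m)\big)=\big(H_\varepsilon(n',l)\otimes H_{\varepsilon'}(n,m)\big)[I_f],
\end{equation}
and similarly for $Q_{f,D}$.

\subsection{A torsion theorem}

\begin{Theorem}\label{torsion}
Let $f\in\New_k(N)$ be ordinary at $p$, with $k\geq4$. Then $Q_f$ is torsion. Consequently $Q_{f,D}$ is torsion for some finite set $D$.
\end{Theorem}

\begin{proof}
The second assertion follows from the first because ranks are finite.

Call an ideal $J\subset\T\otimes\Qb$ \emph{thick} if $(\M_\varepsilon\otimes\Qb)/J$ is not torsion. Let $\mathbb D$ be the division ring of fractions of $\Z_p[[K_1]]\otimes\Qb$. The space $\mathbb D\otimes\M_\varepsilon$ has finite length under the commuting actions of $\mathbb D$ and $\T\otimes\Qb$. Let $J_1,\dots,J_b\subset\T\otimes\Qb$ be the annihilators of its simple quotients. Each $J_i$ is thick, and every thick ideal lies in some $J_i$.

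Suppose that $Q_f$ is not torsion. For a character $\lambda$ of $\T$, let $m_n(\lambda)$ be its multiplicity in $H_{\varepsilon'}(n,2)$. If $m_n(\lambda)>0$, put $I_\lambda=(\mathrm{id}\otimes\lambda)(I_f)$. By \eqref{count} and Lemma \ref{harris}(ii), for large $n$ and all $n'\geq n$,
\[
\sum_\lambda m_n(\lambda)\dim H_\varepsilon(n',2)[I_\lambda]\geq\tfrac12d_{n'}d_n .
\]
Divide by $d_{n'}$ and let $n'\to\infty$. By Lemma \ref{harris}(i), only those $\lambda$ with $I_\lambda$ thick contribute. Since $\dim H_\varepsilon(n',2)\ll d_{n'}$, these $\lambda$ have total multiplicity $\gg d_n$. Hence there is one $J=J_i$ such that
\[
\sum_{I_\lambda\subset J}m_n(\lambda)\gg d_n
\]
for infinitely many $n$.

Let $\cA$ be the set of newforms $g$ of weight $2$ and type $\varepsilon$ with $\lambda_g(J)=0$. Let $\cB$ be the set of newforms $h$ of weight $2$ and type $\varepsilon'$ with $I_{\lambda_h}\subset J$. The Eisenstein part of \eqref{ES} has dimension $o(d_n)$. So $\cB$ satisfies hypothesis (b) of Theorem \ref{blocks}. As $J$ is thick, Lemma \ref{harris}(ii) shows that $\cA$ satisfies hypothesis (a).

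By construction, $I_f$ vanishes on $\cA\times\cB$. Proposition \ref{unbal} applies because $k\geq2+2$, and it shows that $\Phi_{f,g,h}=0$ on $\cA\times\cB$. This contradicts Theorem \ref{blocks}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{A}]
There are finitely many types, so we may fix $\varepsilon,\varepsilon'$. By \eqref{ES} and \eqref{count}, the number of pairs at which $I_{f,D}$ vanishes is at most $\dim\Hom(Q_{f,D},V_l\boxtimes V_m)$. We shall find a finite set $D$ for which this dimension is $O(l+m)$, uniformly in $f$. Propositions \ref{bal} and \ref{unbal} then give the theorem, with $N'=6NM^2\prod_{d\in D}d$.

\medskip\noindent\textbf{Step 1: a single form.} Take $D$ as in Theorem \ref{torsion}. The module $Q_{f,D}$ is defined over a finite extension of $\Q_p$. It therefore has finitely many generators, each killed by a non-zero element of $\Z_p[[K_1^2]]$. Theorem \ref{fu} gives the bound for this $f$.

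\medskip\noindent\textbf{Step 2: a Hida family.} The ordinary newforms of level $N$ lie in finitely many Hida families \cite{Hid}. We may thus restrict to the forms $f$ in one family $\mathbf f$, with $k/2$ in a fixed class modulo $p-1$. Let $\I$ be the coefficient ring of $\mathbf f$. It is a domain, finite and torsion-free over $\Z_p[[T]]$, and weight $k$ corresponds to $T=t_k:=(1+p)^k-1$. Choose one such form $f_0$, and a finite set $D$ for which $Q_{f_0,D}$ is torsion.

As $k$ varies, the forms $e(\theta^{k/2-2}G_\lambda(q)\cdot G_{\lambda'}(q^d))$ are the specialisations of an ordinary $\Z_p[[T]]$-adic form that is bilinear in $(\lambda,\lambda')$. The $\mathbf f$-isotypic projector is regular at classical points, where it specialises to $\pr_f$ \cite{Hid}. Apply this projector, and clear denominators by an element of $\I$ that does not vanish at $f_0$. For $d\in D$, the coordinates generate an ideal of $\T\ct\T\ct\I$. Its specialisation at each $f$ lies in $I_{f,D}$, and its specialisation at $f_0$ generates $I_{f_0,D}$. Let $\mathbf Q$ be the quotient of $\M_\varepsilon\ct\M_{\varepsilon'}\ct\I$ by this ideal.

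We claim that $\mathbf Q$ is torsion over $\Z_p[[K_1^2]][[T]]$. If not, adjunction gives a non-zero $\I[[K_1^2]]$-linear map $\mathbf Q\to\I^\vee[[K_1^2]]$, where $\I^\vee$ is the $\Z_p[[T]]$-dual of $\I$. The power series coefficients of its values generate a non-zero, finitely generated, torsion-free $\I$-module. The fibre of this module at $f_0$ is non-zero. Composing with a non-zero functional on that fibre gives a non-zero homomorphism $Q_{f_0,D}\to\Z_p[[K_1^2]]\otimes\Qb$. This is impossible, and the claim follows.

\medskip\noindent\textbf{Step 3: uniformity.} Each of finitely many generators of $\mathbf Q$ is thus killed by a non-zero element of $\Z_p[[K_1^2]][[T]]$. Write this element as $b(T)\delta(T)$, where $b$ is the greatest common divisor of its coefficients in $\Z_p[[T]]$. Then $\delta(t)\neq0$ for every $t\in p\Z_p$. By Theorem \ref{fu} and the compactness of $p\Z_p$, the kernel of $\delta(t)$ on $V_l\boxtimes V_m$ has dimension $O(l+m)$, uniformly in $t$.

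The module $Q_{f,D}$ is a quotient of $\mathbf Q/(T-t_k)\otimes\Qb$. We therefore have the required uniform bound unless some $b(t_k)$ vanishes. This excludes finitely many $f$. Step 1 covers them, after enlarging $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The \'etale Abel--Jacobi image of the cycle is crystalline at $p$, and its Bloch--Kato logarithm is $\AJ_p$. It lies in the Selmer group because $H^1(\Q_\ell,V_{fgh})=0$ for $\ell\neq p$, by purity. This gives the first assertion.

If $l+m\geq k+4$, the classes $\eta\otimes\omega_{\breve g}\otimes\omega_{\breve h}$ lie in $\Fil^{l+m-2}\subset\Fil^{c+1}$. An algebraically trivial cycle is the image of a divisor of degree zero on a curve under a correspondence. The transposed correspondence sends $\Fil^{c+1}$ into $\Fil^2H^1_{\mathrm{dR}}=0$. So evaluating $\AJ_p$ on these classes factors through the Griffiths group. Distinct pairs $(g,h)$ are separated by Hecke correspondences, which gives the lower bound for the rank.
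\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $n=\lceil a/2\rceil$ and let $g\in\New_l(Mp^a)$. The translates of the newvector of $\pi_{g,p}$ by $\left(\begin{smallmatrix}1&j/p^n\\0&1\end{smallmatrix}\right)$, $j\in\Z$, are all fixed by one conjugate of $K_n$. Restricting their Kirillov functions to $\Z_p^\times$ shows that $\dim\pi_{g,p}^{K_n}\geq(p-1)p^{n-1}$. The same holds for $h$.

By Proposition \ref{unbal}, each pair with vanishing central value thus contributes $\gg p^{2n}$ to the dimension of \eqref{count}, for $n'=n$. By Theorem \ref{torsion} and Lemma \ref{harris}(i), that dimension is $O(p^{5n})$. Hence there are $O(p^{3n})=O(p^{3a/2})$ such pairs.
\end{proof}

\end{document}
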